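# Transversal half-twists and the fundamental groups of branch curve complements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Teicher determined the structure of the quotient $\tilde B_n$ of the braid group by commutators of transversal half-twists. We extend her theorem to a family of groups $\tilde B_n(\Pi,\rho)$, where $\Pi$ is any group and $\rho\in\Pi$ is central; her group is $\tilde B_n(\mathbb Z,1)$. For every smooth projective surface with a 4-very ample line bundle, we show that the fundamental group of the complement of the affine branch curve of a general projection is an explicit member of this family. This proves Teicher's virtual solvability conjecture for such bundles. We also prove two conjectures of Auroux, Donaldson, Katzarkov and Yotov, the second in its full symplectic generality.

## 1. Introduction

### 1.1. Previous results

Two half-twists in $B_n$, $n\ge4$, are *transversal* if their arcs have four distinct endpoints and cross once. Let $\tilde B_n$ be the quotient of $B_n$ by the commutators of such pairs. Teicher's main theorem [T1, Theorem 6.4, Corollary 6.5] says that the pure elements of degree zero in $\tilde B_n$ form a group with abelianization $\mathbb Z^{n-1}$ and commutator subgroup $\mathbb Z/2$. In particular, $\tilde B_n$ is virtually solvable. The result also appears in Moishezon's work; see [ADKY, Lemma 3.1].

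The motivation is geometric. Let $f:X\to\mathbb P^2$ be a general projection of a smooth projective surface embedded by a line bundle $L$. Write $n=L^2$, let $D$ be the branch curve, and put $G=\pi_1(\mathbb C^2\setminus D)$. Meridians of $D$ act on the $n$ sheets by transpositions. The *stabilized group* $G^{\rm st}$ is obtained by making meridians with disjoint transpositions commute. It is also defined for the symplectic coverings $f_k:X\to\mathbb P^2$ of Auroux and Katzarkov [AK].

A superscript $0$ denotes the subgroup of elements with trivial permutation and linking number zero. Let $K$ be the canonical class, and put
$$\Lambda=\{(\alpha\cdot L,\ \alpha\cdot(K+3L)):\alpha\in H_2(X,\mathbb Z)\}\subset\mathbb Z^2 .$$
Three conjectures predict how Teicher's theorem should generalize.

* **(I)** (Teicher [T2]; see [FT].) If $X$ is simply connected and $L$ is sufficiently ample, then $G$ is virtually solvable.
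* **(II)** ([ADKY, Conjecture 1.3].) For every projective surface and every sufficiently high power of an ample bundle, $G=G^{\rm st}$.
* **(III)** ([ADKY, Conjecture 1.6].) For simply connected symplectic $X$ and large $k$, the group $(G^{\rm st})^0$ has abelianization $(\mathbb Z^2/\Lambda)^{n-1}$, and its commutator subgroup is a quotient of $(\mathbb Z/2)^2$.

To my knowledge, these were known only for special families.

* Robb [Ro] proved that $G\cong\tilde B_n$ for linear projections of complete intersections other than hypersurfaces.
* Moishezon and Teicher treated $\mathbb P^2$ and $\mathbb P^1\times\mathbb P^1$. The paper [ADKY, §4] surveys this work and adds $\mathbb F_1$ and the stabilized groups of double covers of $\mathbb P^1\times\mathbb P^1$.
* Friedman and Teicher [FT] proved virtual solvability for surfaces with a suitable degeneration into planes.

The general results were partial.

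* [ADKY, Theorem 1.5] gives a surjection $(G^{\rm st})^0\to(\mathbb Z^2/\Lambda)^{n-1}$ for simply connected $X$.
* Liedtke [Li] computed the quotient of $G^{\rm st}$ obtained by killing squares of meridians and imposing braid relations.
* Shimada [Sh] expressed a related group, the fundamental group of a space of pencils, as a quotient of a subgroup of a surface braid group by a monodromy action.

### 1.2. New results

We write ${}^gh=ghg^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$.

A *marked group of degree $n$* is a group $G$ with a generating conjugacy class $\Gamma$ and a surjection $\theta:G\to S_n$ that sends $\Gamma$ to transpositions. It is *Wirtinger* if it has a presentation with generators in $\Gamma$ and relations of the form ${}^wx=y$, where $x,y$ are generators.

Let $\Gamma_{ij}\subset\Gamma$ be the set of elements over $(ij)$. Two elements of $\Gamma$ are *disjoint* if their transpositions share no letter, and *adjacent* if they share exactly one. Let $G_i$ be the stabilizer of $i$. Let $N_i$ be generated by the elements of $\Gamma$ that fix $i$, and $N_{ij}$ by those that fix both $i$ and $j$. Consider two conditions:

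* **(T)** Disjoint elements commute.
* **(B)** Adjacent elements satisfy $xyx=yxy$.

For a group $\Pi$ with a central element $\rho$, define $\tilde B_n(\Pi,\rho)$ by generators $x_{ij}(a)$, where $1\le i\ne j\le n$ and $a\in\Pi$, and relations
$$x_{ij}(a)=x_{ji}(\rho a^{-1}),\qquad [x_{ij}(a),x_{kl}(b)]=1,\qquad {}^{x_{ij}(a)}x_{jk}(b)=x_{ik}(ab).\tag{R}$$
Here different index letters denote different indices. A Wirtinger marked group has a homomorphism $\delta:G\to\mathbb Z$ with $\delta(\Gamma)=1$. We put $G^0=\ker(\theta,\delta)$.

**Theorem A.** *Let $n\ge4$.*

1. *The Wirtinger marked groups satisfying* (T) *and* (B) *are exactly the groups $G=\tilde B_n(\Pi,\rho)$, with $\Gamma=\{x_{ij}(a)\}$. Here $\Pi\cong G_1/N_1$, and $\rho$ is the class of $x^2$ for any $x\in\Gamma_{12}$.*
2. *$G^0$ is a central extension of $\{(a_i)\in\Pi^n: a_1\cdots a_n\in[\Pi,\Pi]\}$.*
3. *If $\Pi=A$ is abelian, written additively, then $\operatorname{Ab}G^0\cong\{(a_i)\in A^n:\sum a_i=0\}$ as an $S_n$-module. The subgroup $[G^0,G^0]$ is central and isomorphic to*
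$$\kappa(A,\rho)=(A\otimes A)/\langle(\rho-a)\otimes a:\ a\in A\rangle .$$

Teicher's theorem is the case $(\Pi,\rho)=(\mathbb Z,1)$; see Example 3.1.

By a *generic covering* we mean either a general projection of a smooth projective surface, of degree $n\ge4$, or one of the symplectic coverings $f_k$ with $k$ large. Let $R\subset X$ be the ramification curve and $H$ the preimage of the line at infinity. Thus $[H]=L$ and $[R]=K+3L$.

**Theorem B.** *For every generic covering, the meridian $\rho$ of $R$ is central in $\Pi=\pi_1(X\setminus(R\cup H))$, and $G^{\rm st}\cong\tilde B_n(\Pi,\rho)$. If $X$ is simply connected, then $\Pi=\mathbb Z^2/\Lambda$ and*
$$\operatorname{Ab}\,(G^{\rm st})^0\cong(\mathbb Z^2/\Lambda)^{n-1},\qquad [(G^{\rm st})^0,(G^{\rm st})^0]\cong(\mathbb Z/2)^e,$$
*where $e$ is the number of classes among $K$ and $K+L$ that are divisible by $2$ in $H^2(X,\mathbb Z)$.*

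This proves (III), together with the finer description of the commutator subgroup predicted in [ADKY, §5].

A line bundle $L$ is *$k$-very ample* if $H^0(L)\to H^0(L|_Z)$ is onto for every subscheme $Z$ of length at most $k+1$. The $k$-th power of a very ample bundle is $k$-very ample, and so is every sufficiently high power of an ample bundle.

**Theorem C.** *Let $X$ be any smooth complex projective surface, and let $L$ be 4-very ample. Then for a general projection,*
$$\pi_1(\mathbb C^2\setminus D)=G^{\rm st}\cong\tilde B_n\big(\pi_1(X\setminus(R\cup H)),\rho\big).$$

This proves (II). Its projective version follows, since $\pi_1(\mathbb P^2\setminus D)$ is a quotient of $G$.

**Corollary D.** *Let $L$ be 4-very ample.*

1. *Each of $\pi_1(\mathbb C^2\setminus D)$ and $\pi_1(\mathbb P^2\setminus D)$ is virtually solvable if and only if $\pi_1(X)$ is. In particular,* (I) *holds.*
2. *If $X$ is simply connected, both groups are virtually abelian. The Galois closure of $f$ then has fundamental group $(\mathbb Z/m)^{n-2}$, where $m$ is the divisibility of $L$ in $H^2(X,\mathbb Z)$.*

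Liedtke [Li] obtained $(\mathbb Z/m)^{n-2}$ as a quotient of this last group.

The number 4 cannot be lowered to 2. For $(\mathbb P^2,\mathcal O(2))$, the curve $D$ is the nine-cuspidal sextic, whose group is known not to be virtually solvable. We do not decide the 3-very ample case.

**Sources of ideas.** Versions of Theorem A with involutive generators are due to Rowen–Teicher–Vishne [RTV], Liedtke [Li] and Sinchuk [Si]. Related quotients of Artin groups appear in [ALV]. The computation in §3 is modelled on Steinberg symbols [St]. In §5 we use Shimada's lifted monodromy, and his idea of passing to a space of pencils fibred by linear systems on curves [Sh].

## 2. Proof of Theorem A(1) and A(2)

### 2.1. The groups $\tilde B_n(\Pi,\rho)$

Let $G=\tilde B_n(\Pi,\rho)$, and let $\Gamma$ be its set of generators. By (R), conjugation by $x_{ij}(a)$ interchanges $\Gamma_{jk}$ and $\Gamma_{ik}$ and fixes $\Gamma_{kl}$ pointwise. It also preserves $\Gamma_{ij}$, which is the set of conjugates of elements of $\Gamma_{kj}$ by elements of $\Gamma_{ik}$. Thus $\Gamma$ is closed under conjugation. By (R) it is a single class, so $G$ is a Wirtinger marked group.

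View $\Pi\wr S_n$ as a group of monomial matrices. Let $m_{ij}(a)$ have entry $a$ at $(i,j)$, entry $\rho a^{-1}$ at $(j,i)$, and entry $1$ at $(k,k)$ for $k\ne i,j$. These matrices satisfy (R), so they define a homomorphism
$$\Psi:G\to\Pi\wr S_n .$$
It is injective on $\Gamma$. Hence $\ker\Psi$ centralizes $\Gamma$, and **$\ker\Psi$ is central**. The matrices also satisfy $m_{jk}(b)^{-1}m_{ij}(a)m_{jk}(b)=m_{ik}(ab)$. By injectivity on $\Gamma$, the same identity holds in $G$, and this gives (B).

To identify $G_1/N_1$, form a groupoid on $\{1,\dots,n\}$ whose arrows $j\to i$ are the cosets $gN_j$ with $\theta(g)(j)=i$. It is generated by the arrows $[x_{ij}(a)]:j\to i$. Since $x_{ij}(a)\in N_k$, we have
$$[x_{ij}(a)]\,[x_{jk}(b)]=[x_{ik}(ab)].$$
So the arrows $[x_{ij}(1)]$ identify all the objects consistently. Under this identification $[x_{ij}(a)]$ becomes an element $\lambda_{ij}(a)\in G_1/N_1$, with $\lambda_{ij}(1)=1$ and $\lambda_{ij}(a)\lambda_{jk}(b)=\lambda_{ik}(ab)$.

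It follows that $\lambda_{ij}$ is independent of $i,j$ and is a surjective homomorphism $\Pi\to G_1/N_1$. The $(1,1)$ entry of $\Psi$ is a left inverse, and it sends $x_{12}(a)^2$ to $\rho$. This identifies $G_1/N_1$ and $\rho$ as claimed.

Put $h_{ij}(a)=x_{ij}(a)x_{ij}(1)^{-1}$. These elements generate the same subgroup as all the $xy^{-1}$ with $x,y\in\Gamma$ and $\theta(x)=\theta(y)$, so that subgroup is normal. In the quotient, each $\Gamma_{ij}$ becomes a single element $t_{ij}$. The squares $t_{ij}^2$ are central and conjugate, hence equal, and killing them gives $S_n$ by its Coxeter presentation. Therefore the $h_{ij}(a)$ generate $G^0$.

The matrix $\Psi(h_{ij}(a))$ is diagonal, with $a$ in position $i$ and $a^{-1}$ in position $j$. Also, $\Psi([h_{ik}(b),h_{ij}(a)])$ has $[b,a]$ in position $i$ and $1$ elsewhere on the diagonal. Hence $\Psi(G^0)$ is the group in A(2), which proves A(2).

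### 2.2. Recognition

Now let $G$ be any Wirtinger marked group satisfying (T) and (B). For adjacent $x\in\Gamma_{ij}$ and $y\in\Gamma_{jk}$, put
$$x\circ y=xyx^{-1}=y^{-1}xy\in\Gamma_{ik}.$$
This operation is bijective in each variable. If $z\in\Gamma_{kl}$ and the four indices are distinct, then $(x\circ y)\circ z=x\circ(y\circ z)$, because $x$ and $z$ commute.

**Units.** Choose any $e_{1j}\in\Gamma_{1j}$. For distinct $j,k\ge2$, define $e_{jk}$ by $e_{1j}\circ e_{jk}=e_{1k}$. Associativity and cancellation give $e_{jk}\circ e_{kl}=e_{jl}$ for distinct $j,k,l\ge 2$.

Define $e_{j1}$ by $e_{j1}\circ e_{1k}=e_{jk}$. Composing with $e_{kl}$ shows that this does not depend on $k$. Composing with $e_{1l}$ shows that $e_{jk}\circ e_{k1}=e_{j1}$. Thus $e_{ij}\circ e_{jk}=e_{ik}$ for all distinct $i,j,k$.

**Coordinates.** Attach a copy of $\Gamma_{ij}$ to each *ordered* pair $(i,j)$. Consider the bijections
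$$\ell_{ki}:\Gamma_{ij}\to\Gamma_{kj},\quad x\mapsto e_{ki}\circ x,\qquad\qquad r_{jk}:\Gamma_{ij}\to\Gamma_{ik},\quad x\mapsto x\circ e_{jk}.$$
For four distinct indices, associativity gives the following identities on $\Gamma_{ij}$:
$$\ell_{lk}\ell_{ki}=\ell_{li},\qquad r_{kl}r_{jk}=r_{jl},\qquad \ell_{ki}r_{jl}=r_{jl}\ell_{ki}.$$
The first two imply $\ell_{ik}=\ell_{ki}^{-1}$ and $r_{kj}=r_{jk}^{-1}$.

The ordered pairs, the bijections and the three identities correspond to the vertices, edges and two-dimensional faces of the polytope $\operatorname{conv}\{\varepsilon_i-\varepsilon_j\}\subset\mathbb R^n$. Indeed, the proper faces of this polytope are the products of two simplices with disjoint index sets. Its boundary is $S^{n-2}$, which is simply connected. So the bijections identify all the copies consistently with one set $\Pi$. Write $x_{ij}:\Pi\to\Gamma_{ij}$ for the resulting bijections.

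Each triple $(i,j,k)$ defines a product on $\Pi$ by $x_{ij}(a)\circ x_{jk}(b)=x_{ik}(ab)$. Replacing $i$ or $k$ by a fourth index $l$ does not change this product, by associativity. Neither does replacing $j$, because $(x\circ e_{jl})\circ(e_{lj}\circ y)=x\circ y$. These replacements connect all triples. The product is therefore independent of the triple, associative, and bijective in each variable. Hence $\Pi$ is a group.

**The central element.** Let
$$x=x_{ij}(a)=x_{ji}(a'),\qquad y=x_{jk}(b)=x_{kj}(b'),\qquad z=x\circ y=x_{ki}(c).$$
Then $y\circ z=x$ and $z\circ x=y$. Hence $a'=bc$ and $b'=ca$, so $a'a=bb'$.

Thus $a'a$ takes a single value $\rho_j$ on all elements of $\Gamma$ that move $j$. Moreover $\rho_i=aa'=a\rho_ja^{-1}$ for every $a$. So all the $\rho_j$ equal one central element $\rho$, and the relations (R) hold in $G$.

We obtain a homomorphism $\tilde B_n(\Pi,\rho)\to G$ that is bijective on the distinguished conjugacy classes. Lift the generators of a Wirtinger presentation of $G$ through this bijection. The two sides of each relation lift to elements of the distinguished class with the same image, so they are equal. The lifts therefore define an inverse homomorphism. This proves A(1). ∎

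## 3. Proof of Theorem A(3)

Let $\Pi=A$ be abelian, so that now $h_{ij}(a)=x_{ij}(a)x_{ij}(0)^{-1}$. Suppose $\Psi(g)=\operatorname{diag}(g_1,\dots,g_n)$, and put $b=g_i-g_j$. Then ${}^gx_{ij}(a)=x_{ij}(a+b)$, so
$$[g,h_{ij}(a)]=h_{ij}(a+b)\,h_{ij}(b)^{-1}h_{ij}(a)^{-1}=:c(b,a).\tag{1}$$
In particular $c(b,a)=[h_{ik}(b),h_{ij}(a)]$.

The group $\ker\theta$ is a central extension of an abelian group. Its commutators are central in $G$ and depend biadditively on the images under $\Psi$. So $c$ is biadditive, and conjugation shows that it does not depend on $i,j$.

Computing $[h_{jk}(a),x_{ij}(0)]$ in two ways gives
$$h_{ij}(-a)=h_{jk}(a)\,h_{ik}(a)^{-1}.\tag{2}$$
Interchanging $i$ and $j$ shows that $h_{ji}(a)=h_{ij}(a)^{-1}$. The first relation of (R) gives $h_{ji}(a)=h_{ij}(\rho-a)h_{ij}(\rho)^{-1}$. Together these say that $c(\rho-a,a)=1$. So $c$ induces a surjection
$$\bar c:\kappa(A,\rho)\to[G^0,G^0].$$

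For a subgroup $A'\subset A$, let $c(A,A')$ be generated by the $c(a,a')$ with $a\in A$ and $a'\in A'$. Let $M(A')$ be generated by $c(A,A')$ and the $h_{ij}(a')$. Modulo $c(A,A')$, the $h_{ij}(a')$ commute and are additive in $a'$, by (1). By (2), every element of $M(A')$ is then congruent to some $\prod_{i<n}h_{in}(a_i)$ with $a_i\in A'$. Since $\Psi$ determines the $a_i$,
$$M(A')\cap\ker\Psi=c(A,A').\tag{3}$$
Taking $A'=A$ gives $G^0\cap\ker\Psi=[G^0,G^0]$. This proves the assertion about $\operatorname{Ab}G^0$. It remains to show that $\bar c$ is injective.

**Reduction to the free case.** Polarizing the defining relation of $\kappa$ gives $a\otimes b=-b\otimes a$. Hence $\kappa(A/A',\rho)$ is the quotient of $\kappa(A,\rho)$ by the image of $A\otimes A'$.

The kernel of $\tilde B_n(A,\rho)\to\tilde B_n(A/A',\rho)$ is generated by the conjugation-invariant set of elements
$$x_{ij}(a+a')x_{ij}(a)^{-1}=c(a,a')h_{ij}(a').$$
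So this kernel is $M(A')$. By (3), injectivity of $\bar c$ passes from $A$ to $A/A'$. We may therefore assume that $A$ is free abelian, with a basis consisting of $\rho$ and an ordered family $(b_\alpha)$.

Every element of $\kappa(A,\rho)$ then has the form
$$\sum_{\alpha<\beta}m_{\alpha\beta}\,b_\alpha\otimes b_\beta+\epsilon_0\,\rho\otimes\rho+\sum_\alpha\epsilon_\alpha\,b_\alpha\otimes b_\alpha,\qquad m_{\alpha\beta}\in\mathbb Z,\quad \epsilon_0,\epsilon_\alpha\in\mathbb Z/2.\tag{4}$$
Suppose that $\bar c$ kills this element. Two representations show that all its coefficients vanish.

**The Heisenberg representation.** Project $(A,\rho)$ onto $(\mathbb Zb_\alpha\oplus\mathbb Zb_\beta,0)$. Let $\mathcal H\to\mathbb Z^2$ be the integer Heisenberg group. Divide $\mathcal H\wr S_n$ by the diagonal matrices whose entries are central and have product $1$.

In this quotient the matrix $m_{ij}(\tilde a)$, formed with $\rho$ trivial, depends only on the image of $\tilde a$ in $\mathbb Z^2$. This gives a representation of $\tilde B_n(\mathbb Z^2,0)$ that sends $c(b,a)$ to $\operatorname{diag}([\tilde b,\tilde a],1,\dots,1)$. Hence $m_{\alpha\beta}=0$.

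**The spin representation.** For $(\Pi,\rho)=(\{\pm1\},-1)$, the matrices $m_{ij}(a)$ are quarter turns in coordinate planes of $\mathbb R^n$. Lift each to $\operatorname{Spin}(n)$ along the shortest rotation path. This lifting commutes with conjugation, so the lifts satisfy (R).

The symbol $c(-1,-1)$ maps to the Clifford commutator $[\varepsilon_1\varepsilon_3,\varepsilon_1\varepsilon_2]=-1$. Consequently $\epsilon_0+\sum\epsilon_\alpha\chi(b_\alpha)=0$ for every $\chi:A\to\mathbb Z/2$ with $\chi(\rho)=1$. So $\epsilon_0$ and all the $\epsilon_\alpha$ vanish. This proves A(3). ∎

**Example 3.1.** The group $\tilde B_n$, marked by its half-twists, is Wirtinger. It satisfies (T) and (B) by [ADKY, Lemmas 3.3 and 3.4]. In terms of the standard generators $\sigma_i$, the stabilizer of the first strand is generated by $\sigma_1^2,\sigma_2,\dots,\sigma_{n-1}$. So $\Pi$ is generated by $\rho$. The homomorphism $\sigma_i\mapsto x_{i,i+1}(0)$ to $\tilde B_n(\mathbb Z,1)$ shows that $\rho$ has infinite order. Thus $\tilde B_n\cong\tilde B_n(\mathbb Z,1)$, and $\kappa(\mathbb Z,1)=\mathbb Z/2$, as in Teicher's theorem.

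## 4. Proof of Theorem B

Consider one more condition on a marked group. It passes to marked quotients.

* **(L)** $N_1$ acts transitively, by conjugation, on the elements of $\Gamma$ that move $1$.

**Lemma 4.1.** *Let $n\ge 4$. Suppose that* (T) *and* (L) *hold, and that one adjacent pair satisfies the braid relation. Then* (B) *holds.*

*Proof.* We may take the pair to be $x\in\Gamma_{12}$ and $y\in\Gamma_{13}$. Let $O$ be the $N_{12}$-orbit of $y$, and put
$$O'=\{{}^tz:\ k\ge3,\ z\in O\cap\Gamma_{1k},\ t\in\Gamma_{2k}^{\pm1}\}\subset\Gamma_{12}.$$
We show that $O\cup O'$ is $N_1$-invariant. The group $N_{12}$ preserves $O$ and centralizes $O'$. So it suffices to consider $u\in\Gamma_{2j}^{\pm1}$ with $j\ge3$.

If $z\in O\cap\Gamma_{1k}$, then ${}^uz=z$ for $k\ne j$, and ${}^uz\in O'$ for $k=j$.

Now take ${}^tz\in O'$. Conjugating both $t$ and $z$ by an element of $N_{12}$ does not change ${}^tz$, so we may assume $k\ne j$. Then $u$ commutes with $z$, and $utu^{-1}\in\Gamma_{jk}^{\pm1}\subset N_{12}$. Hence ${}^{ut}z={}^{utu^{-1}}z\in O$.

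By (L), it follows that $O=\bigcup_{k\ge3}\Gamma_{1k}$. Since $N_{12}$ centralizes $x$, the element $x$ satisfies the braid relation with all of $O$. Conjugating by $x$ gives the same for $\bigcup_{k\ge3}\Gamma_{2k}$. As $\Gamma$ is one conjugacy class, (B) follows. ∎

Now let $f$ be a generic covering. Let $G=\pi_1(\mathbb C^2\setminus D)$, and let $\Gamma$ be the class of meridians. We use three known facts.

**(F1)** The curves $R$ and $H$ are smooth, connected and transverse. The map $f$ has only folds and cusps, and $D$ has only nodes and cusps [CF; A2, §3]. By the Zariski–van Kampen theorem, $G$ is a Wirtinger marked group, and the meridian $\zeta$ of the line at infinity is central. A node gives a commuting disjoint pair of meridians. A cusp gives an adjacent pair satisfying the braid relation. See [ADKY, §2].

**(F2)** The curve $D$ has a cusp. In the algebraic case, $\pi_1(\mathbb P^2\setminus D)$ would otherwise be abelian by the Fulton–Deligne theorem [De], whereas it maps onto $S_n$. In the symplectic case, counting Euler characteristics gives
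$$3n-\chi(R)-\chi(X)=12L^2+9KL+2K^2-\chi(X)$$
cusps, and this is positive for large $k$.

**(F3)** If $S$ is the boundary of a tubular neighbourhood of $R$, then $\pi_1(S)\to\pi_1(X\setminus R)$ is onto. The reason is that, up to homotopy, $X\setminus R$ is obtained from $S$ by attaching cells of dimension at least two.

In the algebraic case, $K+3L$ is ample by Reider's theorem [Re], and this is the Andreotti–Frankel argument for the affine surface $X\setminus R$. In the symplectic case, $R$ is the zero set of the Jacobian of $f_k$, which is asymptotically holomorphic and uniformly transverse to zero [A2, Definition 3.2(3), Theorem 3.1]. For such sections and large $k$, every critical point of the logarithm of the norm has index at least two. This is Donaldson's proof of the Lefschetz theorem [Do, Proposition 39]; see [A1, §5.1] for twisted bundles.

**Lemma 4.2.** *We have $G_1/N_1=\pi_1(X\setminus(R\cup H))$, and $G$ satisfies* (L).

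*Proof.* Covering theory gives $G_1=\pi_1(X\setminus(f^{-1}(D)\cup H))$. The meridians of $D$ that fix sheet $1$ lift exactly to the meridians of $f^{-1}(D)\setminus R$. Killing them gives $\Pi=\pi_1(X\setminus(R\cup H))$.

For $x\in\Gamma_{12}$, the element $x^2$ lifts to a meridian $\rho$ of $R$. The element $\zeta$ lifts to a meridian $\mu$ of $H$. So $\mu$ is central in $\Pi$, and $\Pi/\langle\mu\rangle=\pi_1(X\setminus R)$.

Remove from $R$ the finitely many points lying over singular points of $D$ or over infinity. Let $U$ be a thin punctured tubular neighbourhood of what remains, and take the base point of sheet $1$ in $U$. The map $f$ sends $U$ into a punctured tubular neighbourhood of the smooth part of $D$. The latter is an oriented punctured-disc bundle, so its meridian $x$ is central in its fundamental group. Hence the image of $\pi_1(U)$ in $G_1$ centralizes $x$.

The map $\pi_1(U)\to\pi_1(S)$ is onto. By (F3), $\pi_1(U)$ and $\mu$ therefore generate $\Pi$. Since $\zeta$ also centralizes $x$, we get $G_1=N_1\cdot\operatorname{Cent}_{G_1}(x)$.

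Finally, $G_1$ is transitive on the meridians that move $1$: if ${}^gx$ moves $1$, then $g$ or $gx$ fixes $1$. This proves (L). ∎

*Proof of Theorem B.* The group $G^{\rm st}$ is Wirtinger and satisfies (T). By (F2) and Lemmas 4.1 and 4.2, it satisfies (B).

If $x,y$ are disjoint meridians, one of them fixes $1$, say $y$. Then so does ${}^xy$, and hence $[x,y]\in N_1$. These commutators form a conjugation-invariant set, so stabilization does not change $G_1/N_1$. Theorem A(1) now shows that $\rho$ is central and that $G^{\rm st}\cong\tilde B_n(\Pi,\rho)$. We also obtain a central extension
$$1\to\langle\mu,\rho\rangle\to\Pi\to\pi_1(X)\to1.\tag{5}$$

Suppose that $X$ is simply connected. Then $\Pi=A$ is abelian, by (5). The exact sequence
$$H_2(X)\to H_2(X,X\setminus(H\cup R))=\mathbb Z^2\to H_1(X\setminus(H\cup R))\to0$$
gives $A=\mathbb Z^2/\Lambda$, with $\mu=(1,0)$ and $\rho=(0,1)$.

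By §3, the coefficients in (4) are uniquely determined, so $\kappa(\mathbb Z^2,\rho)=(\mathbb Z/2)^2$. Hence $\kappa(A,\rho)$ is killed by $2$ and equals $\kappa(A/2A,\rho)$. There are three cases:

* If $A/2A$ has dimension two, this group is $(\mathbb Z/2)^2$.
* If $A/2A$ has dimension one and $\rho\notin2A$, it is $\mathbb Z/2$.
* Otherwise it is zero.

In each case its rank is the number of characters $\chi:A\to\mathbb Z/2$ with $\chi(\rho)=1$. Such a character with $\chi(\mu)=0$ exists exactly when $K+3L$ is even. One with $\chi(\mu)=1$ exists exactly when $K+4L$ is even. Theorem A(3) completes the proof. ∎

## 5. Proof of Theorem C

By Theorem B, we only have to prove (T) for $G$. We map $G$, with central kernel, to the fundamental group of a space $W$ of triples of sections. In $\pi_1(W)$, a single singularity produces Teicher's transversal relation. We then show that this one relation forces all disjoint meridians to commute.

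### 5.1. The parameter space

Let $V=H^0(X,L)$. We use three consequences of 4-very ampleness.

**(a)** If $Z$ has length at most four, then $I_Z\otimes L$ is globally generated. Indeed, enlarging $Z$ by length one always imposes a new condition on sections.

**(b)** Sections have arbitrary 1-jets at two distinct points. Indeed, a linear functional on the 1-jets at a point factors through a subscheme of length at most two. A linear dependence would therefore be carried by a scheme of length at most four.

**(c)** We have $n\ge5$. By (b), $X$ spans a projective space of dimension at least five. So $n\ge4$, with equality only for a surface of minimal degree. Such a surface contains lines or conics, and $L$ is not 4-very ample on those.

Let $\mathcal B\subset V^3$ be the set of triples $s=(s_0,s_1,s_2)$ without common zero. Each defines a finite map $f_s:X\to\mathbb P^2$. Let $D_s$ be the push-forward of its ramification divisor. It has degree $L(K+3L)$ and varies continuously with $s$. We use the affine coordinates $(s_0/s_2,\,s_1/s_2)$.

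Let $Z(s)$ be the scheme $\{s_0=s_1=0\}$, which has length $n$. Put
$$\Delta=\{s\in\mathcal B: Z(s)\text{ is not reduced}\},\qquad W=\mathcal B\setminus\Delta .$$
The hypersurface $\Delta$ is irreducible, because it is the image of an open subset of a vector bundle over $\mathbb P(TX)$.

Suppose that $Z(s)$ has exactly one non-reduced point $p$, of length at most four. Then $V^2\to\mathcal O_{Z(s),p}^2$ is onto. By the versality criterion for complete intersections [Lo, Chapter 6], the family of germs near $s$ is the pull-back of the miniversal deformation under a submersion. Near $s$, the hypersurface $\Delta$ is the pull-back of the discriminant.

For general $s$, the map $z\mapsto(s_0-z_1s_2,\ s_1-z_2s_2,\ s_2)$ induces a homomorphism
$$\iota:G=\pi_1(\mathbb C^2\setminus D_s)\to\pi_1(W).$$
The local model of a fold shows that $\iota$ sends meridians of $D_s$ to meridians of $\Delta$. The monodromy of $Z(s)$ extends $\theta$ to $\pi_1(W)$.

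### 5.2. The kernel of $\iota$ is central

**Lemma 5.1.** *The general $D_s$ has a node. Outside a subset of codimension at least two in $\mathcal B$, the divisor $D_s$ is reduced and does not contain the line at infinity.*

*Proof.* The divisor $D_s$ contains the line at infinity only if $\{s_2=0\}$ is non-reduced. This happens in codimension at least two, since all members of a Lefschetz pencil are reduced.

If $D_s$ has a multiple affine component, then infinitely many affine fibres of $f_s$ have at most $n-2$ points. Each such fibre contains a subscheme $Z$ of one of two types:

* a scheme of length three supported at one point;
* a disjoint union of two non-reduced schemes of length two.

These form irreducible families of dimensions four and six respectively. For each type, put
$$I=\{(s,z,Z):\ s\in\mathcal B,\ z\in\mathbb C^2,\ Z\subset f_s^{-1}(z)\}.$$
For fixed $(z,Z)$, the inclusion imposes six, respectively eight, independent linear conditions on $s$. So $I$ is irreducible of dimension $\dim\mathcal B$.

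We claim that some point of $I$ is isolated in its fibre over $\mathcal B$. For the first type, take a cusp of a general projection, which exists by (F2).

For the second type, choose $s_0$ with smooth zero curve $C$, a general $s_2$, and distinct points $p,q\in C$ where $s_2\neq0$. Take $s_1$ general among the sections vanishing on the divisor $2p+2q$ of $C$. By (a), $s\in\mathcal B$ and both zeros are exactly double. So $f_s$ has folds at $p$ and $q$. By (b), the corresponding branches of $D_s$ have different tangents. This gives an isolated point.

Hence $I$ dominates $\mathcal B$. For the second type, this shows that the general $D_s$ has a node. Moreover, the points of $I$ that are not isolated in their fibres form a proper closed subset. Its fibres have positive dimension, so its image has dimension at most $\dim\mathcal B-2$. ∎

**Proposition 5.2.** *The kernel of $\iota$ is central in $G$.*

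*Proof.* Let $\mathcal W=\{(s,z)\in\mathcal B\times\mathbb C^2:z\notin D_s\}$. The substitution defining $\iota$ gives an isomorphism $\mathcal W\cong W\times\mathbb C^2$. Under it, $\iota$ is induced by the inclusion of a fibre of $\mathcal W\to\mathcal B$.

This projection is a locally trivial fibration $\mathcal W^\circ\to\mathcal B^\circ$ over a dense Zariski open set [V]. The groups $\pi_1(\mathbb C^2\setminus D_s,z)$ form a local system on $\mathcal W^\circ$. So $\pi_1(\mathcal W^\circ)$ acts on $G$, and loops in the fibre act by conjugation. It suffices to show that this action factors through $\pi_1(\mathcal W)$.

The kernel of $\pi_1(\mathcal W^\circ)\to\pi_1(\mathcal W)$ is normally generated by loops $(s(t),z^*)$. Here $s(t)$ is a small circle about a general point $s^*$ of a divisor in $\mathcal B$, and $z^*\notin D_{s^*}$.

By Lemma 5.1, there is a line $\ell$ through $z^*$ that meets $D_{s^*}$ in $\deg D_{s^*}$ distinct affine points. The same holds for all $s$ in a ball about $s^*$. The punctured lines $\ell\setminus D_s$ form a trivial family over this ball, so our loop acts trivially on $\pi_1(\ell\setminus D_s,z^*)$. By Zariski's theorem, this group maps onto $\pi_1(\mathbb C^2\setminus D_s,z^*)$. So the loop acts trivially on $G$. ∎

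### 5.3. One transversal relation

Call $s\in\mathcal B$ a *quadruple point* if $Z(s)$ has exactly one non-reduced point $p$, with local ring $\mathbb C[\xi]/(\xi^4)$. By versality, $s$ has small neighbourhoods $\mathcal N$ with $\pi_1(\mathcal N\cap W)=B_4$.

This isomorphism records the motion of the $\xi$-coordinates of the four zeros near $p$. Any two choices of $\xi$ are isotopic, so the isomorphism is well defined up to conjugation.

**Lemma 5.3.** *There is a quadruple point $s$ for which $B_4\to\pi_1(W)$ factors through $\tilde B_4$, and for which $\{s_0=0\}$ is smooth and transverse to $\{s_2=0\}$.*

*Proof.* In local coordinates at a point of $X$, let $Z=\{\xi^2=\eta^2=0\}$. By (a) and Bertini's theorem, two general sections of $I_Z\otimes L$ cut out $Z$ together with reduced points. Complete them to a point of $\mathcal B$. The miniversal deformation of $Z$ is
$$\xi^2+a\eta+b=0,\qquad\eta^2+c\xi+d=0.$$
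It is weighted homogeneous. So the local fundamental group of $W$ at this point is $\pi_1(\mathbb C^4\setminus\mathcal D)$, where $\mathcal D$ is the discriminant.

For $a\ne0$, eliminating $\eta$ gives
$$(\xi^2+b)^2+a^2(c\xi+d)=0 .$$
For fixed $a$, this parametrizes bijectively the monic quartics with no cubic term. Hence $\{\operatorname{Re}a<0\}\setminus\mathcal D$ has fundamental group $B_4$. This is also the local group at the quadruple points $(-\epsilon,0,0,0)$.

On the plane $c=0$, $d=-1$, use the coordinates $u=-b-a$ and $v=-b+a$. The four zeros are $(\pm\sqrt u,\,1)$ and $(\pm\sqrt v,\,-1)$. So $\mathcal D$ meets this plane in $\{uv=0\}$.

Start at $(u,v)=(1,-1)$. Move $u$ along the real axis almost to $0$, go once around $0$, and return, keeping $v$ fixed. Define a second loop in the same way with $v$. These loops commute, because they lie in different factors of $(\mathbb C^*)^2$.

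Both loops lie in $\{\operatorname{Re}a<0\}$, since $a=(v-u)/2$. There they represent the half-twists along $[-1,1]$ and $[-i,i]$, which are transversal. All transversal pairs in $B_4$ are conjugate [T1, Claim 1.1(d)]. So the map from $B_4$ factors through $\tilde B_4$.

Finally, take one of these quadruple points and apply a general element of $GL_2(\mathbb C)$ near the identity to $(s_0,s_1)$. Since $Z(s)$ is curvilinear, Bertini's theorem shows that $\{s_0=0\}$ becomes smooth. Then perturb $s_2$ to obtain transversality. These small changes preserve $Z(s)$ and the local homomorphism. ∎

### 5.4. From one relation to all

**Proposition 5.4.** *In $\pi_1(W)$, meridians of $\Delta$ with disjoint transpositions commute.*

*Proof.* Let $T$ be the variety of triples $\tau=(t_0,t_2,Z)$, with $t_0,t_2\in V$, such that:

* the curve $C_\tau=\{t_0=0\}$ is smooth;
* the scheme $Q_\tau=C_\tau\cap\{t_2=0\}$ is finite and reduced;
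* $Z$ is an effective divisor of degree three on $C_\tau\setminus Q_\tau$.

The variety $T$ is smooth and irreducible. The spaces $E_\tau=\{t_1\in V:t_1|_Z=0\}$ form a vector bundle $E\to T$.

Each $t_1\in E_\tau$ gives a *residual section* of $L|_{C_\tau}(-Z)$. By 4-very ampleness, the residual sections form a very ample linear system, of degree $n-3\ge2$. Let $\Delta_\tau\subset E_\tau$ be the locus where the residual section has a multiple zero. It is a cone over the dual variety of the embedded curve, so it is an irreducible hypersurface.

For $q\in C_\tau$, let $P_q\subset E_\tau$ be the hyperplane where the residual section vanishes at $q$. If $Z$ is reduced, then $(t_0,t_1,t_2)\in W$ exactly when $t_1$ lies in
$$E_\tau^*=E_\tau\setminus\Big(\Delta_\tau\cup\bigcup_{q\in Q_\tau\cup Z}P_q\Big).$$

By generic topological triviality [V], there is a dense Zariski open set $T^\circ\subset T$ over which $Z$ is reduced and $E$ is locally trivial compatibly with these hypersurfaces and their singular loci. Put $E^*=\bigcup_{\tau\in T^\circ}E_\tau^*$.

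**Step 1.** *Let $\tau\in T^\circ$, and take a base point in $E_\tau^*$. Every meridian $y$ of $\Delta$ whose transposition fixes $Z$ pointwise is the image of a meridian of $\Delta_\tau$ in $\pi_1(E^*_\tau)$.*

Let $\mathcal B_3$ be the variety of pairs consisting of a point $s\in\mathcal B$ and a set of three simple points of $Z(s)$. It is étale over $\mathcal B$. It is irreducible because $\theta$ is onto, and it contains $E^*$ as a Zariski open subset.

Represent $y$ by a path and a small disc transverse to $\Delta$. Since $\theta(y)$ fixes $Z$ pointwise, both lift to $\mathcal B_3$. So $y$ lifts to a meridian of a component of the preimage of $\Delta$.

At a general point of $\Delta$, the curve $\{s_0=0\}$ is smooth and transverse to $\{s_2=0\}$. This holds because $\Delta$ is irreducible and Lemma 5.3 provides one such point. So a general point of our component lies on $\Delta'=\bigcup_\tau\Delta_\tau\subset E$. The hypersurface $\Delta'$ is irreducible, being the image of a vector bundle over the universal curve, and it dominates $T$.

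We may therefore move the disc to a general point of $\Delta'$. By generic smoothness, we may place it inside a fibre $E_{\tau'}$ with $\tau'\in T^\circ$. By general position, we may take the path in $E^*$. Trivializing the family along the projection of this path deforms the loop into a meridian of $\Delta_\tau$ in $E_\tau^*$. This proves Step 1.

**Step 2: a pencil through the quadruple point.** Take $s$, $p$ and $\mathcal N$ as in Lemma 5.3, and put $\tau_0=(s_0,s_2,3p)$. The residual section of $s_1$ has simple zeros. One of them is $p$, and none lies in $Q_{\tau_0}$.

For $\omega=(\tau,t_1,w)\in E\oplus E$ and $\lambda\in\mathbb C$, put
$$\Phi(\omega,\lambda)=(t_0,\ t_1+\lambda w,\ t_2).$$
When the residual sections of $t_1$ and $w$ have no common zero, they define a map $\varphi_\omega=-t_1/w:C_\tau\to\mathbb P^1$ of degree $n-3$. The line $\lambda\mapsto t_1+\lambda w$ meets $\Delta_\tau$ at the critical values of $\varphi_\omega$. It meets $P_q$ at $\varphi_\omega(q)$.

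Choose a general $w_0\in E_{\tau_0}$, and let $\omega_0=(\tau_0,s_1,w_0)$. The point $s_1$ is not on the hypersurface $\Delta_{\tau_0}\cup\bigcup_{q\in Q_{\tau_0}}P_q$, so a general line through $s_1$ is transverse to it. Thus $\varphi_{\omega_0}$ has simple critical points. Its values at these points and at the points of $Q_{\tau_0}$ are finite, nonzero and pairwise distinct. Call these the *outer values*. Note also that $\varphi_{\omega_0}(p)=0$.

Choose small disjoint closed discs about $0$ and about the outer values. Let the first be $\mathbb D=\{|\lambda|\le\epsilon\}$, with $\epsilon$ so small that $\Phi(\omega_0,\mathbb D)\subset\mathcal N$. Let $\Sigma\subset\mathbb C$ be the complement of the interiors of all these discs.

Choose a neighbourhood $\Omega$ of $\omega_0$ of the form $(\text{ball})\times\operatorname{Sym}^3(\text{disc})$, where the second factor records the $\xi$-coordinates of $Z$. If $\Omega$ is small enough, the following hold for all $\omega\in\Omega$:

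1. Each outer disc contains exactly one outer value of $\varphi_\omega$, in its interior, and there are no other outer values. This holds because simple critical points vary holomorphically, and their number is fixed by the Riemann–Hurwitz formula.
2. The set $\varphi_\omega(Z)$ lies in the interior of $\mathbb D$, and $\Phi(\omega,\mathbb D)\subset\mathcal N$.
3. The four zeros of $\Phi(\omega,\epsilon)$ near $p$ consist of $Z$ and one more point, and these lie in two fixed disjoint discs of the $\xi$-plane. This holds because at $\omega_0$ the zeros are $3p+p'$ with $p'\ne p$.

Let $\Omega^*\subset\Omega$ be the subset where $Z$ is reduced. By 1 and 2,
$$\Phi(\Omega^*\times\Sigma)\subset W.\tag{6}$$

Fix $\omega=(\tau,t_1,w)\in\Omega^*$ with $\tau\in T^\circ$ and with $(t_1,w)$ general in $E_\tau^2$. Use $\Phi(\omega,\epsilon)$ as base point. By 3, we can choose standard generators $\sigma_1,\sigma_2,\sigma_3$ of $\pi_1(\mathcal N\cap W)=B_4$ so that $\pi_1(\Omega^*)$ maps onto $\langle\sigma_1,\sigma_2\rangle$. Number the zeros accordingly, so that $Z=\{1,2,3\}$.

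Let $J\subset\pi_1(W)$ be the image of $\langle\sigma_1,\sigma_2\rangle$, and let $J^c$ be its centralizer. Then $JJ^c$ is a subgroup, and $J^c$ is normal in it.

**Step 3.** *The image of $\pi_1(E_\tau^*)$ lies in $JJ^c$.*

By Zariski's theorem, $\pi_1(E^*_\tau)$ is generated by loops in the general line $t_1+\lambda w$. By 1, it is therefore generated by loops in $\Sigma$ and loops in $\mathbb D\setminus\varphi_\omega(Z)$. Loops in $\Sigma$ map into $J^c$, by the product structure (6).

Loops in $\mathbb D\setminus\varphi_\omega(Z)$ lie in $\mathcal N$ and keep $Z$ fixed. So they are pure braids in $B_4$, and they lie in $\langle\sigma_1,\sigma_2,\sigma_3^2\rangle$.

In $\tilde B_4$, Teicher's quadrangle relation [T1, Lemma 1.2] reads
$$\sigma_1^2\sigma_3^2=\sigma_2^2\,\sigma^2,$$
where $\sigma$ is the half-twist along the fourth side of the quadrangle. That side is disjoint from the arc of $\sigma_2$. The left side of the relation commutes with $\sigma_1$, and the right side commutes with $\sigma_2$. By Lemma 5.3, $\sigma_1^2\sigma_3^2$ therefore maps into $J^c$. Hence $\sigma_3^2$ maps into $JJ^c$, which proves Step 3.

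**Step 4: conclusion.** A loop in $\Sigma$ around one critical value is a meridian of $\Delta_\tau$, and it maps into $J^c$. All meridians of the irreducible hypersurface $\Delta_\tau$ are conjugate in $\pi_1(E^*_\tau)$. By Step 3, they all map into $J^c$. By Step 1, the meridian $\sigma_1$ then commutes with every meridian of $\Delta$ over a transposition $(ij)$ with $i,j\ge4$.

The centralizer of $\sigma_1$ contains these meridians and $\sigma_3$. So it realizes every permutation of $\{3,\dots,n\}$. Since $n\ge5$, conjugating by this centralizer shows that $\sigma_1$ commutes with every meridian over $(ij)$ with $i,j\ge3$. All meridians of $\Delta$ are conjugate, so the proposition follows. ∎

### 5.5. End of the proof

The marked group $\iota(G)$ satisfies (T), by Proposition 5.4. By (F2) and Lemmas 4.1 and 4.2, it also satisfies (B).

By Lemma 5.1, $D$ has a node. So $G$ contains a commuting disjoint pair $x,y_0$, and we may take $x\in\Gamma_{12}$.

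For every $g\in N_{12}$, the commutator $[x,g]$ lies in $\ker\iota$, which is central by Proposition 5.2. Hence $g\mapsto[x,g]$ is a homomorphism from $N_{12}$ to an abelian group. It kills central elements of $G$, so it factors through $\iota(N_{12})$.

By (B), adjacent meridians fixing $1$ and $2$ become conjugate in $\iota(N_{12})$. Since $n\ge5$, any two meridians fixing $1$ and $2$ are joined by a chain of adjacent ones of this kind. The homomorphism therefore takes a single value on all of them, and that value is $[x,y_0]=1$.

Thus $x$ commutes with every meridian disjoint from it. So $G$ satisfies (T), and $G=G^{\rm st}$. Theorem C now follows from Theorem B. ∎

## 6. Proof of Corollary D

By Theorem C, $G=\tilde B_n(\Pi,\rho)$. Also $\pi_1(\mathbb P^2\setminus D)=G/\langle\zeta\rangle$, with $\zeta$ central.

**(1)** The group $G$ is a central extension of a subgroup of $\Pi\wr S_n$. Conversely, $\Pi$ is a quotient of the finite-index subgroup $G_1$. So $G$ is virtually solvable if and only if $\Pi$ is. By (5), this holds if and only if $\pi_1(X)$ is virtually solvable. Dividing by the central element $\zeta$ does not affect this property.

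**(2)** Let $X$ be simply connected, so that $\Pi=A=\mathbb Z^2/\Lambda$. The subgroup $\ker\theta=\langle G^0,x^2\rangle$, where $x\in\Gamma$, has finite index and is finitely generated. By equation (1), its commutator subgroup is $c(A,A)$, which has order at most four. A finitely generated group with finite commutator subgroup has centre of finite index. So $G$ is virtually abelian, and so is its quotient by $\zeta$.

The fundamental group of the Galois closure is the kernel of
$$G/\langle\!\langle x^2,\zeta\rangle\!\rangle\to S_n;$$
see [MT; Li]. Conjugation by $x_{ik}(0)^2$ sends $x_{ij}(a)$ to $x_{ij}(a+\rho)$, and $A/\langle\rho\rangle=\mathbb Z/m$. Hence
$$G/\langle\!\langle x^2\rangle\!\rangle=\tilde B_n(\mathbb Z/m,0)/\langle x^2\rangle .$$
On the right, $x^2$ is central because it lies in $\ker\Psi$.

Since $\kappa(\mathbb Z/m,0)=0$, Theorem A(3) identifies the kernel of the map from this group to $S_n$ with $\{(a_i)\in(\mathbb Z/m)^n:\sum a_i=0\}$. The central element $\zeta$ maps to $(\mu,\dots,\mu)$, and $\mu$ generates $\mathbb Z/m$. The quotient is $(\mathbb Z/m)^{n-2}$. ∎

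## References

* [A1] D. Auroux, *Asymptotically holomorphic families of symplectic submanifolds*, Geom. Funct. Anal. 7 (1997).
* [A2] D. Auroux, *Symplectic maps to projective spaces and symplectic invariants*, Turkish J. Math. 25 (2001); arXiv:math/0007130.
* [ADKY] D. Auroux, S. K. Donaldson, L. Katzarkov, M. Yotov, *Fundamental groups of complements of plane curves and symplectic invariants*, Topology 43 (2004); arXiv:math/0203183.
* [AK] D. Auroux, L. Katzarkov, *Branched coverings of $\mathbb{CP}^2$ and invariants of symplectic 4-manifolds*, Invent. Math. 142 (2000).
* [ALV] M. Amram, R. Lawrence, U. Vishne, *Artin covers of the braid groups*, J. Knot Theory Ramifications 21 (2012).
* [CF] C. Ciliberto, F. Flamini, *On the branch curve of a general projection of a surface to a plane*, Trans. Amer. Math. Soc. 363 (2011).
* [De] P. Deligne, *Le groupe fondamental du complément d'une courbe plane n'ayant que des points doubles ordinaires est abélien*, Séminaire Bourbaki, exp. 543.
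* [Do] S. K. Donaldson, *Symplectic submanifolds and almost-complex geometry*, J. Differential Geom. 44 (1996).
* [FT] M. Friedman, M. Teicher, *On fundamental groups related to degeneratable surfaces: conjectures and examples*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 11 (2012).
* [Li] C. Liedtke, *Fundamental groups of Galois closures of generic projections*, Trans. Amer. Math. Soc. 362 (2010); arXiv:math/0505406.
* [Lo] E. Looijenga, *Isolated Singular Points on Complete Intersections*, Cambridge Univ. Press, 1984.
* [MT] B. Moishezon, M. Teicher, *Simply-connected algebraic surfaces of positive index*, Invent. Math. 89 (1987).
* [Re] I. Reider, *Vector bundles of rank 2 and linear systems on algebraic surfaces*, Ann. of Math. 127 (1988).
* [Ro] A. Robb, *On branch curves of algebraic surfaces*, AMS/IP Stud. Adv. Math. 5 (1997).
* [RTV] L. Rowen, M. Teicher, U. Vishne, *Coxeter covers of the symmetric groups*, J. Group Theory 8 (2005).
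* [Sh] I. Shimada, *Generalized Zariski–van Kampen theorem and its application to Grassmannian dual varieties*, arXiv:0906.1074.
* [Si] S. Sinchuk, *Parametrized symmetric groups and the second homology of a group*, arXiv:1705.10912.
* [St] R. Steinberg, *Lectures on Chevalley Groups*, Yale University, 1968.
* [T1] M. Teicher, *On the quotient of the braid group by commutators of transversal half-twists and its group actions*, arXiv:alg-geom/9703025.
* [T2] M. Teicher, *New invariants for surfaces*, arXiv:math/9902152.
* [V] J.-L. Verdier, *Stratifications de Whitney et théorème de Bertini–Sard*, Invent. Math. 36 (1976).
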